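\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Corner formation for vortex patches]
{Finite-time corner formation for planar vortex patches with Dini continuous tangent}
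\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vortex patches of the incompressible Euler equations in the whole plane, just below the regularity class $C^{1,\gamma}$. We prove that a corner with interior angle in $(\pi/2,3\pi/2)$ disappears instantly in both time directions: for small $t\neq0$ the boundary is a $C^1$ curve with Dini continuous tangent, and the velocity is Lipschitz. This confirms the obtuse case of the behavior predicted by Cohen and Danchin.

As a consequence, for every $\nu>1$ there is a simply connected patch whose tangent has the modulus of continuity $|\log\rho|^{-\nu}$, keeps this modulus up to a finite time, and then forms a corner. Hence the global regularity theorem of Chemin and of Bertozzi and Constantin does not extend to any log-H\"older class. As in the axisymmetric blow-up of Shao, Wei, Zhang and Zhang, many scales contribute to the strain at once. Here the vorticity has homogeneity zero, and the singularity is self-similar in the variable $t\log(1/r)$.
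\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the two-dimensional incompressible Euler equations in vorticity form:
\begin{equation}\label{Euler}
\begin{cases}
\pa_t\omega+u\cdot\nabla\omega=0,\qquad (t,x)\in\R\times\R^2,\\
u=\nabla^\perp\Delta^{-1}\omega,\\
\omega|_{t=0}=\mathbf 1_{D_0},
\end{cases}
\end{equation}
where $D_0$ is a bounded domain. By the theorem of Yudovich \cite{Yud}, \eqref{Euler} has a unique global solution with bounded vorticity. It is a \emph{vortex patch}: $\omega(t)=\mathbf 1_{D(t)}$, where $D(t)=\Phi(t,D_0)$ and $\Phi$ is the flow of $u$.

Majda \cite{Majda} raised the question of whether a regular patch boundary can become singular in finite time. Buttke \cite{Buttke} reported corners in numerical computations, and Dritschel and McIntyre \cite{DM} disputed this finding. Chemin \cite{Chemin} then proved that a boundary of class $C^{1,\gamma}$, $0<\gamma<1$, stays in this class for all time. Other proofs were given by Bertozzi and Constantin \cite{BC} and by Serfati \cite{Serfati}. Finite-time singularities are known for patches driven by more singular Biot--Savart laws; see for instance \cite{KRYZ}. For \eqref{Euler}, $C^2$ regularity may be lost instantly \cite{KL}, but the boundary then remains $C^{1,\gamma}$.

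H\"older continuity of the tangent is more than is needed for the velocity to be Lipschitz: Dini continuity suffices. The proofs of global regularity do not reach this level, because they bound $\|\nabla u\|_{L^\infty}$ by the logarithm of a H\"older norm. For continuous vorticity the same difficulty was overcome by Vishik \cite{Vishik}, who proved global regularity in the critical Besov spaces. This suggests the following question, which to our knowledge has remained open.

\smallskip
\noindent\emph{Does a patch with Dini continuous tangent keep a $C^1$ boundary and a Lipschitz velocity for all time?}
\smallskip

\subsection{Patches with corners}

Since \eqref{Euler} is reversible, this question is tied to the evolution of corners. Danchin \cite{Danchin} showed that the regular part of a singular boundary remains regular. At the corner itself the velocity gradient diverges logarithmically. On the basis of numerical simulations, Cohen and Danchin \cite{CD} predicted that an acute corner instantly becomes a cusp and that an obtuse corner instantly becomes flat; see also Carrillo and Soler \cite{CS}.

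Elgindi and Jeong \cite{EJ} showed that corners persist under $m$-fold rotational symmetry with $m\geq3$, and that they are ill-posed in general. They also derived a formal system of ordinary differential equations for the angle, in the variable $t\log(1/r)$. Using this system, Elgindi and Jo \cite{EJo} proved cusp formation for acute corners. Their work is the closest to the present one. It describes the patch through the proportion of small discs that it fills. Information of this kind does not decide whether the boundary has a tangent, or whether $\nabla u$ is bounded, and we are not aware of an earlier result in which a corner gains such regularity.

\subsection{Main result}

We identify $\R^2$ with $\C$.

\begin{definition}\label{Def.corner}
A bounded domain $D_0$ \emph{has a corner of angle $\Theta$} if $\pa D_0$ is a simple closed curve whose positively oriented arclength parametrization $Z_*$ belongs to $C^{1,\gamma}([0,L])$ for some $\gamma\in(0,1)$, and the interior angle at $Z_*(0)=Z_*(L)$ is $\Theta$.
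\end{definition}

We regard $Z_*$ as a function on $\T:=\R/L\Z$. After a rigid motion we may assume that
\begin{equation}\label{normal}
Z_*(0)=0,\qquad Z_*'(0\pm)=w^\pm:=e^{\pm ib/2},\qquad b:=\pi-\Theta .
\end{equation}

\begin{theorem}[Flattening of corners]\label{Thm.flat}
Let $\Theta\in(\pi/2,3\pi/2)\setminus\{\pi\}$. There is a number $s=s(\Theta)>2$, with $s(\Theta)\to\infty$ as $\Theta\to\pi/2$, which has the following property. If $D_0$ has a corner of angle $\Theta$ and $1<\nu<s-1$, then there are $T,C>0$ such that the solution of \eqref{Euler} satisfies:
\begin{enumerate}
\item {\bf Regularity of the boundary:} for $0<|t|\leq T$, $\pa D(t)$ is a $C^1$ simple closed curve, and its positively oriented unit tangent $\tau$ obeys
\begin{equation}\label{modulus}
|\tau(t,x)-\tau(t,y)|\leq C\Bigl(1+|t|\log_+\frac1{|x-y|}\Bigr)^{-\nu},\qquad x,y\in\pa D(t).
\end{equation}
\item {\bf Lipschitz velocity:} $\|\nabla u(t)\|_{L^\infty}\leq C/|t|$ for $0<|t|\leq T$. The function $\|\nabla u(t)\|_{L^\infty}$ is integrable neither on $(-T,0)$ nor on $(0,T)$.
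\item {\bf Asymptotic self-similarity:} there are profiles $\vartheta^\pm$, depending only on $\Theta$, such that under \eqref{normal}
\[
\lim_{t\downarrow0}\tau\bigl(t,\Phi(t,Z_*(\pm e^{-\xi/t}))\bigr)=e^{i\vartheta^\pm(\xi)}\qquad\text{for every }\xi>0 .
\]
\end{enumerate}
\end{theorem}

Starting the solution at time $-T$ answers the question above in the negative.

\begin{theorem}[Finite-time corner formation]\label{Thm.blowup}
For every $\nu>1$ there are a bounded simply connected domain $D_0$ and a time $T>0$ with the following properties. For $0\leq t<T$, the boundary $\pa D(t)$ is a $C^1$ curve whose tangent has modulus of continuity $O(|\log\rho|^{-\nu})$ as $\rho\to0$, and $\|\nabla u(t)\|_{L^\infty}\leq C/(T-t)$. At time $T$ the patch has a corner, and
\[
\int_0^T\|\nabla u(t)\|_{L^\infty}\dd t=\infty .
\]
Moreover, every domain with a corner of angle $\Theta\in(\pi/2,3\pi/2)\setminus\{\pi\}$ arises as $D(T)$ in this way for some $\nu>1$.
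\end{theorem}

\begin{remark}
\begin{enumerate}
\item The theorems involve one patch, with no wall, force or symmetry. In particular, Vishik's theorem has no counterpart for patches with Dini continuous tangent.
\item In Theorem \ref{Thm.flat}, $\pa D(t)$ is never of class $C^{1,\gamma'}$ with $\gamma'>0$, since otherwise \cite{Chemin} would exclude the corner at time $0$. We do not locate the exact threshold between the log-H\"older and the H\"older classes, and we do not treat right angles.
\end{enumerate}
\end{remark}

We take the heuristic of an undepleted strain, summed over many scales, from the construction of self-similar blow-up for axisymmetric flows by Shao, Wei, P.~Zhang and Z.~Zhang \cite{SWZZ}. Their vorticity profile is almost homogeneous of degree zero, so that a large number of scales act at once. The elliptic estimate then says that the velocity is a linear strain, summed over all larger scales, plus a relatively small remainder. The transport estimate, made in coordinates adapted to this strain, returns the scale-invariant bounds that the elliptic estimate needs. The two close on an invariant class. Their profile is also arranged along the streamlines of the strain, so that the strain does not deplete its own source.

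A corner has homogeneity exactly zero, and we prove a strain estimate and a transport estimate with time as the small parameter. When $\Theta$ is close to $\pi/2$, the edges lie close to the axes of the strain that they generate. Depletion is then slow, which is why $s(\Theta)$ is large. The new difficulty is that the adapted coordinates rotate and become infinitely anisotropic at small scales, while the remainder has to be bounded in those coordinates. We obtain this from the affine invariance of the numerator in the contour equation \eqref{Weq}.

Extracting a linear strain from the Biot--Savart law goes back to Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{Elgindi}. Solving backward from the singular configuration is also the strategy of \cite{CMZ}. The profile equations \eqref{profile} are a form of the system in \cite{EJ,EJo}. We claim no priority for them or for the monotonicity of the angle, and we prove all that we need about them.

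\subsection{Organization of the paper}

Section \ref{Sec.map} states the intermediate results and deduces the theorems from them. Section \ref{Sec.profile} solves the profile equations. Sections \ref{Sec.transport} and \ref{Sec.strain} contain the transport estimate and the estimate for the strain. Section \ref{Sec.stab} shows that the profile is stable under the resulting errors. Appendix \ref{App} derives the Lipschitz bound from \eqref{modulus}.

\section{A road-map of the proof}\label{Sec.map}

Fix $D_0$ as in Theorem \ref{Thm.flat}, normalized by \eqref{normal}. Thus $0<|b|<\pi/2$. We write $v\wedge v':=\im(\bar vv')$. For a real-linear map $A$ of $\C$, $|A|$ is its operator norm, and
\begin{equation}\label{linalg}
Av\wedge Av'=(\det A)\,v\wedge v',\qquad |A^{-1}|=|A|/\det A\quad\text{if }\det A>0 .
\end{equation}
Points of $\T$ are represented in $(-L/2,L/2]$, and $|\alpha-\beta|$ is the distance in $\T$.

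\subsection{Contour dynamics and the strain at each scale}

Let $r_k:=r_0e^{-k}$, where $r_0>0$ is fixed in Lemma \ref{Lem.geom} below. We first round off the corner at scale $r_n$, with $n$ large. Take a smooth, even, convex function $\varrho$ with $\varrho(x)=|x|$ for $|x|\geq1/2$, and put
\begin{equation}\label{data}
Z^0(\alpha):=Z_*(\alpha)+i\sin(b/2)\bigl(r_n\varrho(\alpha/r_n)-|\alpha|\bigr),\qquad W^0:=\pa_\alpha Z^0 .
\end{equation}
The function $E(\alpha):=Z_*(\alpha)-\alpha\cos(b/2)-i|\alpha|\sin(b/2)$ is $C^{1,\gamma}$ near $0$, with $E'(0)=0$, and
\begin{equation}\label{W0}
W^0(\alpha)=\cos(b/2)+i\sin(b/2)\varrho'(\alpha/r_n)+E'(\alpha).
\end{equation}
So $W^0(\alpha)$ is within $|E'(\alpha)|$ of the segment $\cL:=[w^-,w^+]$. It follows that, for all large $n$, $Z^0$ is a simple $C^{1,\gamma}$ curve with
\begin{equation}\label{chord0}
|Z^0(\alpha)-Z^0(\beta)|\geq c_0|\alpha-\beta|,
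\end{equation}
where $c_0>0$ depends only on $D_0$.

We use the following form of the global regularity theorem \cite{Chemin,BC}; see \cite[Section 8.3]{MB}. The boundary of the patch bounded by $Z^0$, parametrized by the flow, belongs to $C^1(\R;C^{1,\gamma}(\T))$, satisfies a chord-arc condition at each time, and moves with velocity
\[
-\frac1{2\pi}\int_\T\log|Z(t,\alpha)-Z(t,\beta)|\,W(t,\beta)\dd\beta,\qquad W:=\pa_\alpha Z .
\]
We subtract the position of the particle $\alpha=0$, so that from now on $Z(t,0)=0$. Differentiate the velocity in $\alpha$ and use $\mathrm{p.v.}\int_\T\pa_\beta\log|Z(\alpha)-Z(\beta)|\dd\beta=0$. Since $(z\cdot v)v'-(z\cdot v')v=(v\wedge v')\,iz$, we obtain
\begin{equation}\label{Weq}
\pa_tW(\alpha)=-\frac i{2\pi}\int_\T\frac{W(\alpha)\wedge W(\beta)}{\ov{Z(\alpha)}-\ov{Z(\beta)}}\dd\beta .
\end{equation}

Split $\T$ into the pieces
\[
I_0:=\{|\alpha|\geq r_1\},\qquad I_k:=\{r_{k+1}\leq|\alpha|\leq r_k\}\ \ (1\leq k<n),\qquad I_n:=\{|\alpha|\leq r_n\},
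\]
and let $O_k:=I_0\cup\dots\cup I_{k-1}$, with $O_0:=\emptyset$. The part of \eqref{Weq} that comes from scales larger than $r_k$ is approximately $M_kW(\alpha)$, where
\begin{equation}\label{Mk}
M_kv:=\frac i{2\pi}\int_{O_k}\frac{v\wedge W(\beta)}{\ov{Z(\beta)}}\dd\beta=\sigma_k\bar v+p_kv,
\end{equation}
\[
\sigma_k:=\frac1{4\pi}\int_{O_k}\frac{\mathrm dZ}{\bar Z},\qquad p_k:=-\frac1{4\pi}\int_{O_k}\frac{\mathrm d\bar Z}{\bar Z}.
\]
The coordinates adapted to scale $k$ are given by the real-linear maps $A_k(t)$ that solve
\[
\pa_tA_k=M_kA_k,\qquad A_k(0)=\mathrm{Id}.
\]
In particular $A_0\equiv\mathrm{Id}$. We set
\[
V_k^\pm:=A_kw^\pm=|V_k^\pm|e^{i\theta_k^\pm},\qquad z_k^\pm:=e^{2i\theta_k^\pm},\qquad B_k:=\theta_k^+-\theta_k^-,\qquad \delta_k:=\frac{\det A_k}{|A_k|^2},
\]
where $\theta_k^\pm$ is continuous in $t$ and $\theta^\pm_k(0)=\pm b/2$. Thus $B_k$ is the turning angle of the corner seen at scale $k$. By \eqref{Mk},
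\begin{equation}\label{theta}
\pa_t\theta_k^\pm=\im\bigl(\sigma_ke^{-2i\theta_k^\pm}\bigr)+\im p_k,\qquad
\pa_t\log|V_k^\pm|=\re\bigl(\sigma_ke^{-2i\theta_k^\pm}\bigr)+\re p_k .
\end{equation}

\subsection{Self-similar formulation}

If $Z(\beta)$ were equal to $\beta V_k^\pm$ on the two halves of $I_k$, then $\sigma_{k+1}-\sigma_k$ would equal $(z_k^+-z_k^-)/(4\pi)$. The ansatz $\theta_k^\pm(t)=\vartheta^\pm(kt)$, $\sigma_k(t)=S(kt)/t$ therefore leads to
\begin{equation}\label{profile}
\begin{cases}
\xi\,\pa_\xi\vartheta^\pm=\im\bigl(Se^{-2i\vartheta^\pm}\bigr),\qquad 4\pi\,\pa_\xi S=e^{2i\vartheta^+}-e^{2i\vartheta^-},\\
\vartheta^\pm(0)=\pm b/2,\qquad S(0)=0 .
\end{cases}
\end{equation}

\begin{proposition}[The profile]\label{Prop.profile}
System \eqref{profile} has a $C^1$ solution on $[0,\infty)$ with the following properties. The angle $\cB:=\vartheta^+-\vartheta^-$ satisfies $|\cB|\leq|b|$, and there are $s>2$ and $\vartheta_\infty\in\R$ such that
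\[
\xi\,\cB(\xi)\to0,\qquad \vartheta^\pm(\xi)\to\vartheta_\infty,\qquad S(\xi)\to S_\infty:=\frac s2e^{2i\vartheta_\infty}\qquad\text{as }\xi\to\infty .
\]
The number $s$ depends only on $|b|$, and $s\to\infty$ as $|b|\to\pi/2$.
\end{proposition}

This defines $s(\Theta)$. Fix $\nu\in(1,s-1)$. The next statement concerns only the ordinary differential equations \eqref{theta}.

\begin{proposition}[Stability of the profile]\label{Prop.stab}
There is $K=K(b,\nu)$ such that for every $C_*\geq1$ there is $T_*=T_*(b,\nu,C_*)\in(0,1)$ with the following property. Suppose that $T\leq T_*$ and that, for $0\leq k\leq n$ and $0\leq t\leq T$,
\begin{equation}\label{strain}
|p_k|\leq C_*,\qquad \Bigl|\sigma_k-\frac1{4\pi}\sum_{j<k}(z_j^+-z_j^-)\Bigr|\leq C_*\Bigl(1+t\sum_{j<k}|\sin B_j|\Bigr).
\end{equation}
Then, in the same range,
\begin{gather}
|B_k|\leq K(1+kt)^{-\nu-1},\qquad |B_k|<\frac\pi2,\qquad \Bigl|\log\frac{|V_k^+|}{|V_k^-|}\Bigr|\leq2K+1,\label{stab1}\\
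|\theta_k^\pm(t)-\vartheta^\pm(kt)|\leq3C_*te^{3kt}.\label{stab2}
\end{gather}
\end{proposition}

It is essential that $K$ does not depend on $C_*$.

\subsection{The invariant class}

For a function $f$ on $I_k$ define the scale-invariant norm
\[
\|f\|_k:=\sup_{I_k}|f|+r_k^\gamma\sup\frac{|f(\alpha)-f(\beta)|}{|\alpha-\beta|^\gamma},
\]
where $\alpha$ and $\beta$ range over the same component of $I_k$. By \eqref{W0}, $\|W^0\|_k$ is bounded uniformly in $k$ and $n$.

\begin{definition}
Given $\eps>0$, the solution is \emph{admissible} on $[0,T]$ if, on this interval and for all indices $k$ for which the expressions are defined,
\begin{gather}
\|A_k^{-1}W-W^0\|_k\leq\eps,\qquad |A_k^{-1}A_{k+1}-\mathrm{Id}|\leq\eps,\label{adm1}\\
|B_k|\leq\frac\pi2,\qquad \Bigl|\log\frac{|V_k^+|}{|V_k^-|}\Bigr|\leq2K+2 .\label{adm2}
\end{gather}
\end{definition}

From now on $c$, $C$ and the constants in $\lesssim$ and $\sim$ depend only on $D_0$ and $\nu$. They never depend on $n$, $k$, $t$ or $T\leq1$. The maps $A_k$ degenerate as $kt\to\infty$, but the following lemma shows that they do not degenerate on the directions taken by the curve.

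\begin{lemma}\label{Lem.geom}
There are $\eps\in(0,1/20)$, $r_0>0$ and a compact convex set $\cC$ with $\cL\subset\cC\subset\{\re v>0\}$, all depending only on $D_0$ and $\nu$, such that for large $n$ an admissible solution has the following properties.
\begin{enumerate}
\item One has $\delta_k\sim|\sin B_k|$. For $v,v'\in\cC$,
\[
|A_kv|\geq c|A_k|,\qquad \Bigl|\frac{A_kv}{|A_kv|}-\frac{A_kv'}{|A_kv'|}\Bigr|\leq C\delta_k|v-v'| .
\]
\item If $\alpha\in I_k$, $\beta\in I_j$ and $j\geq k$, then $|Z(\alpha)-Z(\beta)|\sim|A_k||\alpha-\beta|$. If also $k\geq1$ and $\alpha\neq\beta$, then $A_k^{-1}(Z(\alpha)-Z(\beta))/(\alpha-\beta)\in\cC$.
\item For $k\geq1$, the vectors $A_k^{-1}V_{k+1}^\pm$ and $A_k^{-1}W(\alpha)$, $\alpha\in I_k\cup I_{k+1}$, lie in $\cC$. (For $k=n$, the terms with index $n+1$ are omitted.)
\end{enumerate}
\end{lemma}

We fix these $\eps$, $r_0$ and $\cC$. The two main estimates read as follows.

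\begin{proposition}[Transport estimate]\label{Prop.transport}
If the solution is admissible on $[0,T]$, then on this interval
\begin{equation}\label{transport}
\|A_k^{-1}W-W^0\|_k\leq Ct,\qquad |A_k^{-1}A_{k+1}-\mathrm{Id}|\leq Ct .
\end{equation}
\end{proposition}

\begin{proposition}[Strain estimate]\label{Prop.strain}
If the solution is admissible on $[0,T]$, then \eqref{strain} holds on this interval, with a constant $C_*=C_*(D_0,\nu)$.
\end{proposition}

\subsection{Proof of Theorems \ref{Thm.flat} and \ref{Thm.blowup}}

\begin{proof}[Proof of Theorem \ref{Thm.flat}]
If $\omega(t,x)$ solves the Euler equations, so does $\omega(-t,\bar x)$, and reflection preserves the angle of a corner. Hence it suffices to consider $t>0$.

\smallskip
\noindent{\bf Step 1.} \emph{Uniform bounds.}
Choose $T\leq T_*(b,\nu,C_*)$ so small that $CT<\eps$ for the constant in \eqref{transport}. This choice is independent of $n$. For fixed $n$, \eqref{adm1}--\eqref{adm2} are finitely many conditions on continuous functions of time, and they are strict at $t=0$. If they hold on $[0,T']$ with $T'\leq T$, then Propositions \ref{Prop.transport}, \ref{Prop.strain} and \ref{Prop.stab} show that they are strict on $[0,T']$. So the solution is admissible on $[0,T]$.

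By \eqref{stab1}, Lemma \ref{Lem.geom}(1) and $\det A_k=\exp\bigl(2\int_0^t\re p_k\bigr)\sim1$,
\begin{equation}\label{delta}
\delta_k\lesssim(1+kt)^{-\nu-1},\qquad |A_k|^2=\frac{\det A_k}{\delta_k}\gtrsim(1+kt)^{\nu+1}.
\end{equation}

\smallskip
\noindent{\bf Step 2.} \emph{The tangent.}
Write $\tau(\alpha)=W(\alpha)/|W(\alpha)|$. For $k\geq1$, Lemma \ref{Lem.geom}(1),(3) and \eqref{transport} give
\begin{equation}\label{frames}
|\tau(\alpha)-e^{i\theta_k^+}|\lesssim\delta_k\quad(\alpha\in I_k),\qquad
|e^{i\theta_{k+1}^\pm}-e^{i\theta_k^\pm}|\lesssim t\delta_k .
\end{equation}
Let $\alpha\in I_k$ and $\beta\in I_j$ with $j\geq k$. By \eqref{delta} and \eqref{frames},
\[
|\tau(\alpha)-\tau(\beta)|\lesssim\delta_k+\delta_j+t\sum_{k\leq l<j}\delta_l\lesssim(1+kt)^{-\nu}.
\]
For $k=0$ this bound is trivial.

Suppose in addition that $|\alpha-\beta|\leq r_{k+1}-r_{k+2}$. Then the arc between $\alpha$ and $\beta$ lies in $I_k\cup I_{k+1}$, where $A_k^{-1}W$ has bounded scale-invariant H\"older norm. Lemma \ref{Lem.geom} gives $|\tau(\alpha)-\tau(\beta)|\lesssim\delta_k(|\alpha-\beta|/r_k)^\gamma$; for $k=0$ we use $\delta_0=1$ and $|W|\sim1$.

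With $y:=\log_+(r_k/|\alpha-\beta|)$, we have in all cases
\[
|\tau(\alpha)-\tau(\beta)|\lesssim(1+kt)^{-\nu}e^{-\gamma y}\lesssim\bigl(1+t(k+y)\bigr)^{-\nu}.
\]
By Lemma \ref{Lem.geom}(2) and \eqref{delta}, $|Z(\alpha)-Z(\beta)|\gtrsim|\alpha-\beta|\gtrsim e^{-k-y}$. Hence \eqref{modulus} holds for the rounded patches, uniformly in $n$.

\smallskip
\noindent{\bf Step 3.} \emph{The limit $n\to\infty$.}
The rounded initial vorticities are uniformly bounded, have uniformly bounded supports, and converge to $\mathbf 1_{D_0}$ in $L^1$. By the compactness and uniqueness of Yudovich solutions \cite[Section 8.2]{MB}, their flows converge locally uniformly to $\Phi$. Thus $Z(t,\alpha)$ converges uniformly to
\[
Z_\infty(t,\alpha):=\Phi(t,Z_*(\alpha))-\Phi(t,0).
\]
For fixed $k$, \eqref{adm1} and \eqref{delta} give $c\leq|A_k|\leq(1+\eps)^k$. So on $I_k$ the functions $W(t,\cdot)$ are bounded in $C^\gamma$ and bounded away from zero, uniformly in $n>k$. By the Arzel\`a--Ascoli theorem they converge uniformly on $I_k$.

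Consequently $Z_\infty(t,\cdot)$ is $C^1$ on $\T\setminus\{0\}$, with nonzero derivative, and its unit tangent satisfies \eqref{modulus} there. For $t>0$ the tangent therefore extends continuously to $\alpha=0$, and near that point the curve is a $C^1$ graph over the limiting direction. The curve is simple because $\Phi(t,\cdot)$ is a homeomorphism. This proves (1).

\smallskip
\noindent{\bf Step 4.} \emph{Proof of (2) and (3).}
The upper bound in (2) follows from (1) and Lemma \ref{Lem.Lip}. By Lemma \ref{Lem.geom}(2) and \eqref{delta},
\[
|Z_\infty(T,r_k)|\gtrsim(1+kT)^{(\nu+1)/2}\,r_k .
\]
So $\Phi(T,\cdot)$ is not Lipschitz, and $\|\nabla u\|_{L^\infty}$ is not integrable on $(0,T)$.

Finally, fix $\xi>0$, and let $\alpha=\pm e^{-\xi/t}\in I_k$ with $t$ small and $n>k$. Then $kt=\xi+O(t)$. By \eqref{W0} and \eqref{transport}, $A_k^{-1}W(\alpha)=w^\pm+O(t+e^{-\gamma k})$. Lemma \ref{Lem.geom}(1) and \eqref{stab2} show that $\tau(\alpha)=e^{i\vartheta^\pm(\xi)}+o(1)$ as $t\downarrow0$, uniformly in $n$. This proves (3).
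\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm.blowup}]
Given $\nu>1$, choose $\Theta>\pi/2$ so close to $\pi/2$ that $s(\Theta)>\nu+1$. Apply Theorem \ref{Thm.flat} to any domain with a corner of angle $\Theta$, and take $D(-T)$ as the new initial patch. By uniqueness the new solution is $D(t-T)$, and it has the stated properties. For the last assertion, note that $s(\Theta)>2$ for every angle in the stated range, so the interval $(1,s(\Theta)-1)$ is never empty.
\end{proof}

\section{Analysis of the profile equations}\label{Sec.profile}

In this section we reduce \eqref{profile} to a scalar equation. The bound $s>2$, which is what makes the tangent Dini continuous, comes from a Pohozaev identity.

\begin{proof}[Proof of Proposition \ref{Prop.profile}]
The map $(\vartheta^\pm,S)\mapsto(-\vartheta^\pm,\bar S)$ replaces $b$ by $-b$, so we may assume that $b>0$. Let
\[
f(\mu):=\pi^{-2}\sech^2\mu\,\tanh\mu,\qquad \mu_0:=-\log\tan(b/2)>0 .
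\]
Since $f$ is bounded and Lipschitz, the Volterra equation
\[
\mu(\xi)=\mu_0+\int_0^\xi x\log(\xi/x)f(\mu(x))\dd x
\]
has a unique solution on $[0,\infty)$, and it depends continuously on $\mu_0$ on compact intervals. It satisfies
\begin{equation}\label{mu}
\xi\mu'(\xi)=\int_0^\xi xf(\mu(x))\dd x .
\end{equation}
As $f>0$ on $(0,\infty)$, both $\mu$ and $\xi\mu'$ are increasing.

Define $\cB:=2\arctan e^{-\mu}\in(0,b]$. Then $\sin\cB=\sech\mu$ and $\cos\cB=\tanh\mu$. Put
\begin{gather*}
P:=\frac{\xi\mu'}2,\qquad Q:=\frac{\xi\sin\cB}{2\pi},\qquad \psi(\xi):=\frac1\pi\int_0^\xi\sin\cB\cos\cB\dd x,\\
\vartheta^\pm:=\frac{\psi\pm\cB}2,\qquad S:=(P+iQ)e^{i\psi}.
\end{gather*}
Differentiating and using \eqref{mu}, we find
\[
\xi\cB'=-2P\sin\cB,\qquad \xi\psi'=2Q\cos\cB,\qquad P'=Q\psi',\qquad Q'=\frac{\sin\cB}{2\pi}-P\psi' .
\]
The first two identities give $\xi\pa_\xi\vartheta^\pm=Q\cos\cB\mp P\sin\cB=\im(Se^{-2i\vartheta^\pm})$. The last two give $4\pi S'=2i\sin\cB\,e^{i\psi}=e^{2i\vartheta^+}-e^{2i\vartheta^-}$. So \eqref{profile} holds.

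Let $s:=\lim_{\xi\to\infty}\xi\mu'$. If $s\leq1$, then $\mu\leq C+\log(1+\xi)$, hence $f(\mu)\geq c(1+\xi)^{-2}$, and \eqref{mu} gives $s=\infty$, a contradiction. Thus $s>1$, and $\sech\mu=O(\xi^{-1-\eta})$ for some $\eta>0$. It follows that $s<\infty$, that $\xi\cB\to0$, and that $\psi$ has a limit $2\vartheta_\infty$. Since $P\to s/2$ and $Q\to0$, the stated limits follow.

By \eqref{mu},
\[
\bigl((\xi\mu')^2\bigr)'=2\xi^2\mu'f(\mu)=-\pi^{-2}\xi^2(\sech^2\mu)' .
\]
We integrate by parts over $(0,\infty)$. The boundary terms vanish, and so
\begin{equation}\label{Poh}
s^2=\frac2{\pi^2}\int_0^\infty\xi\sech^2\mu\dd\xi>2\int_0^\infty\xi f(\mu)\dd\xi=2s .
\end{equation}
Hence $s>2$. As $b\to\pi/2$ we have $\mu_0\to0$, so $\mu\to0$ uniformly on compact intervals. The equality in \eqref{Poh} then shows that $s\to\infty$.
\end{proof}

\section{Analysis of the transport equation}\label{Sec.transport}

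Let $q:=(1-\eps)^{-1}$. For $\eps<1/20$ we have $q^3<e$. By \eqref{adm1},
\begin{equation}\label{slow}
|A_k^{-1}A_j|\leq q^{|j-k|},\qquad q^{-|j-k|}\leq\frac{|A_j|}{|A_k|}\leq q^{|j-k|}.
\end{equation}

\subsection{The geometry of admissible curves}

\begin{proof}[Proof of Lemma \ref{Lem.geom}]
Let $v=(1-x)w^-+xw^+\in\cL$. By \eqref{adm2} the angle between $V_k^+$ and $V_k^-$ is at most $\pi/2$, so
\[
|A_kv|^2\geq(1-x)^2|V_k^-|^2+x^2|V_k^+|^2\geq\tfrac12\min_\pm|V_k^\pm|^2 .
\]
Since $w^\pm$ form a basis, $|A_k|\leq C(b)\max_\pm|V_k^\pm|$. By \eqref{adm2} again, there is $\kappa\in(0,1/2)$, depending only on $b$ and $K$, such that $|A_kv|\geq2\kappa|A_k|$ on $\cL$.

Let $\cC$ be the closed $\kappa$-neighborhood of $\cL$. It lies in $\{\re v>0\}$, and $|A_kv|\geq\kappa|A_k|$ on $\cC$. Along a segment $v(x)$ in $\cC$, \eqref{linalg} gives
\[
\Bigl|\frac{\mathrm d}{\mathrm dx}\arg A_kv\Bigr|=\frac{\det A_k\,|v\wedge v'|}{|A_kv|^2}\lesssim\delta_k|v'| .
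\]
Also $\sin B_k=\det A_k\sin b/(|V_k^+||V_k^-|)$. This proves (1).

Given $\eps$, choose $r_0<L/4$ so that $|E'|\leq\eps$ on $[-r_0,r_0]$. For $l\geq k$, \eqref{adm1} implies
\begin{equation}\label{inner}
|A_k^{-1}W-W^0|\leq3\eps(1+l-k)q^{l-k}\qquad\text{on }I_l .
\end{equation}
Let $\alpha\in I_k$ and $\beta\in I_j$ with $j\geq k$. The shortest arc between them lies in $\bigcup_{l\geq k}I_l$. It can meet $I_l$ with $l\geq k+2$ only if $|\alpha-\beta|\geq r_{k+1}-r_{k+2}$. Its length inside $I_l$ is therefore at most an absolute constant times $e^{k-l}|\alpha-\beta|$. Integrating \eqref{inner} along the arc, we obtain
\begin{equation}\label{chord}
\bigl|A_k^{-1}(Z(\alpha)-Z(\beta))-(Z^0(\alpha)-Z^0(\beta))\bigr|\leq C_0\eps|\alpha-\beta|,
\end{equation}
where $C_0\geq10$ is an absolute constant.

Now fix $\eps\in(0,1/20)$ with $(C_0+1)\eps\leq\min\{\kappa,c_0/2\}$. For $k=0$, (2) follows from \eqref{chord} and \eqref{chord0}. For $k\geq1$, \eqref{W0} shows that the difference quotient of $Z^0$ is within $\eps$ of $\cL$. So the difference quotient of $A_k^{-1}Z$ lies in $\cC$, and (2) follows from (1). Statement (3) follows from \eqref{adm1}, \eqref{inner} and \eqref{W0}.
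\end{proof}

Taking $\beta=0$ in Lemma \ref{Lem.geom}(2), we record that
\begin{equation}\label{size}
|Z(\alpha)|\sim|A_k||\alpha|\qquad\text{for }\alpha\in I_k .
\end{equation}

\subsection{Proof of Proposition \ref{Prop.transport}}

Fix $k$, and define on all of $\T$
\[
Y:=A_k^{-1}W,\qquad \zeta:=Z/|A_k| .
\]
By \eqref{adm1} and \eqref{slow}, $\|Y\|_j\lesssim q^{|j-k|}$. By \eqref{linalg}, the real-linear map $G:=A_k^{-1}\det A_k/|A_k|$ has norm one. It does not depend on $\alpha$. This is where the affine invariance enters: the factor $\det A_k$ from the numerator of \eqref{Weq} and the factor $|A_k|$ from the denominator exactly compensate for $A_k^{-1}$.

\smallskip
\noindent{\bf Step 1.} \emph{Consecutive coordinates.}
For $k<n$ and $v\in\C$, \eqref{Mk} gives
\[
A_k^{-1}(M_{k+1}-M_k)A_kv=G\Bigl(\frac i{2\pi}\int_{I_k}\frac{v\wedge Y(\beta)}{\ov{\zeta(\beta)}}\dd\beta\Bigr).
\]
By \eqref{size} the right-hand side is $O(|v|)$. Since
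\[
\pa_t(A_k^{-1}A_{k+1})=A_k^{-1}(M_{k+1}-M_k)A_k\,(A_k^{-1}A_{k+1}),
\]
the second estimate in \eqref{transport} follows.

\smallskip
\noindent{\bf Step 2.} \emph{Distant scales.}
By \eqref{Weq} and \eqref{Mk},
\begin{gather*}
\pa_tY(\alpha)=G\Bigl(-\frac i{2\pi}\int_\T Y(\alpha)\wedge Y(\beta)\,H(\alpha,\beta)\dd\beta\Bigr),\\
H(\alpha,\beta):=\frac1{\ov{\zeta(\alpha)}-\ov{\zeta(\beta)}}+\frac{\mathbf 1_{O_k}(\beta)}{\ov{\zeta(\beta)}} .
\end{gather*}
Since $Y(0,\cdot)=W^0$, it remains to bound the $\|\cdot\|_k$ norm of the integral by a constant. On $I_k$ we have $|\zeta|\lesssim r_k$ and $|\pa_\alpha\zeta|\lesssim1$.

Let $\beta\in I_j$ with $j\leq k-2$. Then
\[
H(\alpha,\beta)=\frac{\ov{\zeta(\alpha)}}{\bigl(\ov{\zeta(\alpha)}-\ov{\zeta(\beta)}\bigr)\ov{\zeta(\beta)}} .
\]
By Lemma \ref{Lem.geom}(2) and \eqref{slow}, both factors in the denominator are $\gtrsim q^{j-k}r_j$ in modulus. Hence $|H|+r_k|\pa_\alpha H|\lesssim q^{2(k-j)}r_k/r_j^2$, and $I_j$ contributes $O\bigl((q^3/e)^{k-j}\bigr)$.

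Let $\beta\in I_j$ with $j\geq k+2$. Then $|\zeta(\alpha)-\zeta(\beta)|\gtrsim r_k$, so $|H|+r_k|\pa_\alpha H|\lesssim1/r_k$, and $I_j$ contributes $O\bigl((q/e)^{j-k}\bigr)$.

Both series converge. The term $1/\ov{\zeta(\beta)}$ on $I_{k-1}$ contributes $O(1)$ by \eqref{size}.

\smallskip
\noindent{\bf Step 3.} \emph{Neighboring scales.}
Let $J$ be the union of the pieces $I_j$ with $|j-k|\leq1$. We are left with
\[
R(\alpha):=\int_JY(\alpha)\wedge Y(\beta)\,N(\alpha,\beta)\dd\beta,\qquad N(\alpha,\beta):=\frac1{\ov{\zeta(\alpha)}-\ov{\zeta(\beta)}} .
\]
Rescale $\alpha$ and $\zeta$ by $r_k$, so that $r_k=1$. Then $J$ has bounded length, $I_k$ is at distance $\gtrsim1$ from the endpoints of $J$, and $Y$ and $\pa_\alpha\zeta$ are bounded in $C^\gamma(J)$. Moreover $|\zeta(\alpha)-\zeta(\beta)|\gtrsim|\alpha-\beta|$ on $J$. Therefore
\[
|Y(\alpha)\wedge Y(\beta)|\lesssim|\alpha-\beta|^\gamma,\qquad |N|\lesssim|\alpha-\beta|^{-1},\qquad |\pa_\alpha N|\lesssim|\alpha-\beta|^{-2},
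\]
and $|R|\lesssim1$.

For the H\"older bound it suffices to take $\alpha,\alpha'\in I_k$ with $h:=|\alpha-\alpha'|$ small. The set $|\beta-\alpha|\leq2h$ contributes $O(h^\gamma)$ to both $R(\alpha)$ and $R(\alpha')$. On the rest of $J$, the difference of the integrands is
\[
\bigl(Y(\alpha)-Y(\alpha')\bigr)\wedge Y(\beta)\,N(\alpha,\beta)+Y(\alpha')\wedge Y(\beta)\,\bigl(N(\alpha,\beta)-N(\alpha',\beta)\bigr).
\]
The second term is $O(h|\alpha-\beta|^{\gamma-2})$, and its integral is $O(h^\gamma)$. The first term is $O(h^\gamma)$ when $\beta$ is outside a fixed interval centered at $\alpha$ and contained in $J$. Inside that interval it equals
\[
\frac{\bigl(Y(\alpha)-Y(\alpha')\bigr)\wedge Y(\alpha)}{\ov{\pa_\alpha\zeta(\alpha)}\,(\alpha-\beta)}+O\bigl(h^\gamma|\alpha-\beta|^{\gamma-1}\bigr).
\]
The leading part is odd about $\alpha$ and integrates to zero, and the remainder integrates to $O(h^\gamma)$. Hence $\|R\|_k\lesssim1$, and Proposition \ref{Prop.transport} is proved. \qed

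\section{Analysis of the strain}\label{Sec.strain}

The difficulty in \eqref{strain} is that an error of size $t$ at every scale would not be summable. We show that each error either carries the extra factor $\delta_j$ or telescopes.

\begin{proof}[Proof of Proposition \ref{Prop.strain}]
For $k=0$ there is nothing to prove, so let $k\geq1$. By \eqref{size},
\[
\ell_j:=\log\frac{|Z(r_j)|}{|Z(-r_j)|}=O(1),\qquad 1\leq j\leq n .
\]

\noindent{\bf Step 1.} \emph{The bound for $p_k$.}
The number $-4\pi p_k$ is the increment of $\log\bar Z$ along the arc $O_k$, which runs from $r_k$ to $-r_k$. Its real part is $-\ell_k$.

By Lemma \ref{Lem.geom}(2), $A_k^{-1}Z(r_k)$ has positive real part and $A_k^{-1}Z(-r_k)$ has negative real part. So $Z(-r_k)/Z(r_k)$ is never a positive number, and the increment of $\arg Z$ never lies in $2\pi\Z$. By continuity in time, it stays within $2\pi$ of its initial value. That value is bounded, because at $t=0$ the arc $I_0$ contributes $O(1)$ and $Z(\beta)/\beta\in\cC$ for $0<|\beta|\leq r_1$. Hence $|p_k|\lesssim1$.

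\smallskip
\noindent{\bf Step 2.} \emph{One scale.}
Let $1\leq j<n$ and $\eps_j:=t+e^{-\gamma j}+e^{j-n}$. We repeat the derivation of \eqref{chord}, with \eqref{transport} in place of \eqref{adm1}. Together with \eqref{data}, this gives
\[
\frac{A_j^{-1}Z(\beta)}\beta=w^\pm+O(\eps_j)\qquad\text{for }\beta\in I_j,\ \pm\beta>0 .
\]
The left-hand side and $w^\pm$ both lie in $\cC$. By Lemma \ref{Lem.geom}(1),
\begin{equation}\label{onescale}
\frac{Z(\beta)}{\ov{Z(\beta)}}=z_j^\pm+O(\delta_j\eps_j),\qquad d_j^\pm:=\log\frac{|Z(\pm r_j)|}{|Z(\pm r_{j+1})|}=1+O(\eps_j).
\end{equation}

\smallskip
\noindent{\bf Step 3.} \emph{Summation.}
We use the identity
\[
\frac{\mathrm dZ}{\bar Z}=\frac Z{\bar Z}\dd\log|Z|+\frac12\dd\Bigl(\frac Z{\bar Z}\Bigr).
\]
The exact part contributes $O(1)$ to $\sigma_k$, and so does the piece $I_0$. On each $I_j$ with $j<n$, the total variation of $\log|Z|$ is bounded, by \eqref{size}. So \eqref{onescale} yields
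\[
4\pi\sigma_k=O(1)+\sum_{j=1}^{k-1}\bigl(z_j^+d_j^+-z_j^-d_j^-+O(\delta_j\eps_j)\bigr).
\]
Since $|z_j^+-z_j^-|=2|\sin B_j|\lesssim\delta_j$ and $d_j^+-d_j^-=\ell_j-\ell_{j+1}$,
\[
z_j^+d_j^+-z_j^-d_j^-=z_j^+-z_j^-+O(\delta_j\eps_j)+z_j^-(\ell_j-\ell_{j+1}).
\]
Lemma \ref{Lem.geom}(1),(3) and \eqref{transport} give $|z_{j+1}^--z_j^-|\lesssim t\delta_j$. Summation by parts therefore shows that
\[
\Bigl|\sum_{j=1}^{k-1}z_j^-(\ell_j-\ell_{j+1})\Bigr|\lesssim1+t\sum_{j<k}\delta_j .
\]
As $\delta_j\leq1$, the sum $\sum_{j<k}\delta_j\eps_j$ obeys the same bound. Since $\delta_j\sim|\sin B_j|$, this proves \eqref{strain}.
\end{proof}

\section{Stability of the profile}\label{Sec.stab}

For bounded $kt$ we compare the angles with the profile by Gr\"onwall's inequality. For large $kt$ the strain is close to $S_\infty/t$, and this forces the turning angle to decay.

\begin{proof}[Proof of Proposition \ref{Prop.stab}]
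\noindent{\bf Step 1.} \emph{Comparison with the profile.}
By \eqref{profile},
\[
\pa_t\bigl[\vartheta^\pm(kt)\bigr]=\im\bigl(\hat\sigma_ke^{-2i\vartheta^\pm(kt)}\bigr),\qquad
\hat\sigma_k:=\frac{S(kt)}t=\frac1{4\pi}\int_0^k\bigl(e^{2i\vartheta^+}-e^{2i\vartheta^-}\bigr)(xt)\dd x .
\]
In particular $|\hat\sigma_k|\leq k/(2\pi)$ and $|\pa_\xi\vartheta^\pm|\leq1/(2\pi)$. Let
\[
e_k(t):=\max_{j\leq k,\,\pm}|\theta_j^\pm(t)-\vartheta^\pm(jt)| .
\]
Comparing the integral with its Riemann sum, we find
\begin{equation}\label{Riemann}
\Bigl|\frac1{4\pi}\sum_{j<k}(z_j^+-z_j^-)-\hat\sigma_k\Bigr|\leq ke_k+kt .
\end{equation}
Together with \eqref{theta} and \eqref{strain}, this gives
\[
e_k(t)\leq\int_0^t\bigl(2ke_k(t')+3C_*(1+kt')\bigr)\dd t' .
\]
Hence $e_k(t)\leq3C_*t(1+kt)e^{2kt}$, which implies \eqref{stab2}.

\smallskip
\noindent{\bf Step 2.} \emph{Decay of the turning angle.}
Fix $\eta\in(0,1/10)$ with $s\cos4\eta-2\eta\geq\nu+1$. By Proposition \ref{Prop.profile}, there is $\xi_1\geq1$ such that for $\xi\geq\xi_1$
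\[
|S(\xi)-S_\infty|\leq\eta/4,\qquad |\vartheta^\pm(\xi)-\vartheta_\infty|\leq\eta,\qquad \xi|\cB(\xi)|\leq\eta/8 .
\]
Neither $\eta$ nor $\xi_1$ depends on $C_*$. For $k\geq1$ put $t_k:=\xi_1/k$. By \eqref{stab2}, we may take $T_*$ so small that $C_*T_*\leq\eta$, that $|B_k|<\pi/2$ whenever $kt\leq\xi_1$, and that
\begin{equation}\label{entry}
|\theta_k^\pm(t_k)-\vartheta_\infty|\leq2\eta,\qquad |B_k(t_k)|\leq\frac\eta{4\xi_1}\qquad\text{whenever }t_k\leq T .
\end{equation}
We claim that
\begin{equation}\label{claim}
|B_k(t)|\leq\frac\eta{2\xi_1}\Bigl(\frac{kt}{\xi_1}\Bigr)^{-\nu-1}\qquad\text{for }t_k\leq t\leq T .
\end{equation}
We argue by induction on $k$. Suppose that \eqref{claim} holds for all smaller indices. Let $t\in[t_k,T]$, and let $m\leq k$ be the least integer with $mt\geq\xi_1$. Then
\[
t\sum_{m\leq j<k}|B_j(t)|\leq\frac\eta{2\xi_1}\Bigl(t+\frac{\xi_1}\nu\Bigr)\leq\eta .
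\]
For the indices $j<m$ we use \eqref{Riemann} with $m$ in place of $k$, noting that $mt\leq\xi_1+1$. By \eqref{strain} and \eqref{stab2},
\[
|t\sigma_k-S(mt)|\leq\frac\eta{2\pi}+C(\xi_1)C_*t .
\]
After reducing $T_*$, independently of $k$, we obtain
\begin{equation}\label{dominant}
|t\sigma_k-S_\infty|\leq\eta\qquad\text{for }t_k\leq t\leq T .
\end{equation}

By \eqref{theta} and \eqref{dominant}, each of the functions $\varphi=\theta_k^\pm-\vartheta_\infty$ satisfies
\[
\Bigl|t\pa_t\varphi+\frac s2\sin2\varphi\Bigr|\leq2\eta .
\]
Since $\frac s2\sin4\eta>2\eta$, the bound $|\varphi|\leq2\eta$ in \eqref{entry} persists for $t\geq t_k$. The angle $B_k$ never vanishes, because $A_k$ is invertible. Subtracting the equations for $\theta_k^+$ and $\theta_k^-$, we get
\[
t\pa_t\log\tan\frac{|B_k|}2=-2\re\bigl(t\sigma_ke^{-i(\theta_k^++\theta_k^-)}\bigr)\leq-(s\cos4\eta-2\eta)\leq-\nu-1 .
\]
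Together with \eqref{entry}, this proves \eqref{claim}. The first two bounds in \eqref{stab1} follow, with $K:=2(2\xi_1)^{\nu+1}$.

\smallskip
\noindent{\bf Step 3.} \emph{The lengths.}
By the first bound in \eqref{stab1}, $t\sum_{j<k}|B_j|\leq2K$. So \eqref{strain} gives $|\sigma_k|\leq k+C_*(1+2K)$. By \eqref{theta},
\[
\Bigl|\log\frac{|V_k^+|}{|V_k^-|}\Bigr|\leq2\int_0^t|\sigma_k||B_k|\dd t'\leq2K\int_0^\infty\frac{k\dd t'}{(1+kt')^2}+2KC_*(1+2K)T .
\]
This is at most $2K+1$ when $T_*$ is small.
\end{proof}

\appendix
\section{The Lipschitz bound}\label{App}

The following lemma is the geometric argument of Bertozzi and Constantin \cite{BC}, written for a general modulus of continuity.

\begin{lemma}\label{Lem.Lip}
Let $D$ be a bounded domain whose boundary is a $C^1$ simple closed curve. Suppose that its positively oriented unit tangent satisfies $|\tau(x)-\tau(y)|\leq m(|x-y|)$ for a nondecreasing function $m$. Then $u=\nabla^\perp\Delta^{-1}\mathbf 1_D$ satisfies
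\[
\|\nabla u\|_{L^\infty}\leq C\Bigl(1+|D|+\int_0^4\frac{m(\rho)}\rho\dd\rho\Bigr)
\]
with an absolute constant $C$. For the modulus in \eqref{modulus}, with $\nu>1$ and $0<|t|\leq1$, the integral is $O(1/|t|)$.
\end{lemma}

\begin{proof}
Up to a bounded term, $\nabla u(x)$ is the principal value of $\int_D\mathcal K(x-y)\dd y$. The kernel $\mathcal K$ is even, homogeneous of degree $-2$, and has mean zero on circles. Hence it has mean zero on half circles.

Let $x\notin\pa D$, let $x_0$ be a nearest boundary point, and put $d:=|x-x_0|$. The circles about $x$ of radius $\rho<d$ contribute nothing. Those of radius $\rho>1$ contribute $O(|D|)$ in total.

Let $d\leq\rho\leq1$, and suppose first that $m(4\rho)\leq1/10$. In the disc $B(x_0,4\rho)$ all oriented tangents are within $m(4\rho)$ of $\tau(x_0)$. So every chord of this disc that is normal to $\tau(x_0)$ crosses $\pa D$ always in the same sense, and hence at most once. The boundary arc through $x_0$ is a graph of slope $O(m(4\rho))$ until it leaves the disc. It therefore contains all of $\pa D\cap B(x_0,2\rho)$. Consequently $D\cap\pa B(x,\rho)$ differs from a half circle by a set of angular measure $O(d/\rho+m(4\rho))$.

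If $m(4\rho)>1/10$, the same bound is trivial. Integrating it against $\mathrm d\rho/\rho$ over $[d,1]$ gives the estimate. The last assertion follows from the substitution $X=\log(1/\rho)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} A. L. Bertozzi and P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. 152 (1993), 19--28.

\bibitem{Buttke} T. F. Buttke, \emph{The observation of singularities in the boundary of patches of constant vorticity}, Phys. Fluids A 1 (1989), 1283--1285.

\bibitem{CS} J. A. Carrillo and J. Soler, \emph{On the evolution of an angle in a vortex patch}, J. Nonlinear Sci. 10 (2000), 23--47.

\bibitem{Chemin} J.-Y. Chemin, \emph{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. (4) 26 (1993), 517--542.

\bibitem{CD} A. Cohen and R. Danchin, \emph{Multiscale approximation of vortex patches}, SIAM J. Appl. Math. 60 (2000), 477--502.

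\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, Ann. PDE 11 (2025), 19.

\bibitem{Danchin} R. Danchin, \emph{\'Evolution temporelle d'une poche de tourbillon singuli\`ere}, Comm. Partial Differential Equations 22 (1997), 685--721.

\bibitem{DM} D. G. Dritschel and M. E. McIntyre, \emph{Does contour dynamics go singular?}, Phys. Fluids A 2 (1990), 748--753.

\bibitem{Elgindi} T. M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. (2) 194 (2021), 647--727.

\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, \emph{On singular vortex patches, I: Well-posedness issues}, Mem. Amer. Math. Soc. 283 (2023), no. 1400.

\bibitem{EJo} T. M. Elgindi and M. J. Jo, \emph{Cusp formation in vortex patches}, preprint, 2025.

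\bibitem{KL} A. Kiselev and X. Luo, \emph{Illposedness of $C^2$ vortex patches}, Arch. Ration. Mech. Anal. 247 (2023), 57.

\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v s, \emph{Finite time singularity for the modified SQG patch equation}, Ann. of Math. (2) 184 (2016), 909--948.

\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. (2) 180 (2014), 1205--1220.

\bibitem{Majda} A. Majda, \emph{Vorticity and the mathematical theory of incompressible fluid flow}, Comm. Pure Appl. Math. 39 (1986), S187--S220.

\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{Serfati} P. Serfati, \emph{Une preuve directe d'existence globale des vortex patches 2D}, C. R. Acad. Sci. Paris S\'er. I Math. 318 (1994), 515--518.

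\bibitem{SWZZ} F. Shao, D. Wei, P. Zhang and Z. Zhang, \emph{Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity}, arXiv:2605.19716.

\bibitem{Vishik} M. Vishik, \emph{Hydrodynamics in Besov spaces}, Arch. Ration. Mech. Anal. 145 (1998), 197--214.

\bibitem{Yud} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

\end{thebibliography}

\end{document}
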